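# Sharp Grashof exponents for attractors of the two-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every bounded planar domain with no-slip walls, the Navier–Stokes attractor has dimension at most $CG$, where $G$ is the Grashof number. The best known lower bound was of order $G^{2/3}$. We prove that the linear bound is optimal, by constructing smooth domains and steady flows with at least $cG$ unstable eigenvalues. We also show that the exponent cannot be lowered in a certain fixed domain that is smooth except at one point. On the torus we remove the logarithm from the Constantin–Foias–Temam estimate and obtain the optimal order $G^{2/3}$.

## 1. Introduction

Consider
$$\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0,$$
with a time-independent force $f\in L^2$. The domain $\Omega$ is either a bounded planar domain with $u|_{\partial\Omega}=0$, or $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ with mean-zero fields. The Grashof number is $|\Omega|\,\|f\|_{L^2}/\nu^2$. Let $\mathcal D(\Omega,G)$ be the supremum of the dimension of the global attractor over all data with Grashof number at most $G$. All statements below hold for both the Hausdorff and the fractal dimension.

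**Previous results.** For no-slip walls and large $G$,
$$c_\Omega G^{2/3}\le \mathcal D(\Omega,G)\le CG. \tag{1}$$
The upper bound is due to Temam [T], following Lieb [Li] and Constantin–Foias [CF]. It holds for all bounded domains, smooth or not, with a universal constant; see [I]. The lower bound was recently proved by Kostianko, Ilyin, Stone and Zelik [KISZ] for smooth simply connected domains. They obtain matching bounds when $f$ is measured in $H^{-1}$, and point out that the gap in (1) remains for the standard Grashof number.

On the torus,
$$cG^{2/3}\le \mathcal D(\mathbb T^2,G)\le CG^{2/3}(1+\log G)^{1/3}. \tag{2}$$
The upper bound is due to Constantin, Foias and Temam [CFT] (see [IZ] for a recent account), and the lower bound to Liu [L].

The upper bound in (2) uses the enstrophy balance, which fails at a no-slip wall. Dashti and Robinson [DR] close their paper by asking whether the underlying failure of the Leray projector to commute with the Laplacian can be overcome, noting that this would improve the dimension bound in bounded domains. We show that no improvement valid for all bounded domains exists.

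**Theorem 1.** *Let $\Omega$ be a smooth bounded planar domain and $O\Subset\Omega$ a disc. There are $c,G_0>0$ with the following property. For every $G\ge G_0$ one can remove from $\Omega$ finitely many disjoint closed discs, lying in $O$ and of arbitrarily small total perimeter, so that in the remaining domain some smooth force with Grashof number at most $G$ has a no-slip steady state with at least $cG$ unstable eigenvalues.*

Eigenvalues are counted with algebraic multiplicity. The unstable manifold of a steady state lies in the attractor [BV]. Hence
$$\sup_{\Omega\ \text{smooth, bounded}}\mathcal D(\Omega,G)\asymp G.$$

**Corollary 2.** *Let $\alpha(G)\to\infty$, however slowly. There is a bounded connected domain $\Omega_*$, smooth except at one boundary point, with*
$$\limsup_{G\to\infty}\ \alpha(G)\,\mathcal D(\Omega_*,G)/G=\infty.$$

**Theorem 3.** *For $G\ge1$, $\mathcal D(\mathbb T^2,G)\le CG^{2/3}$. Hence $\mathcal D(\mathbb T^2,G)\asymp G^{2/3}$ as $G\to\infty$.*

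The domains in Theorem 1 depend on $G$, and $\Omega_*$ has infinitely many holes. We do not determine the growth of $\mathcal D(\Omega,G)$ for a fixed smooth no-slip domain.

**Idea of Theorem 1.** Take $\nu\asymp h^2$ and $f=O(h^2)$, so that $G\lesssim h^{-2}$. We want $h^{-2}$ unstable cells of size $h$. Driving them directly needs a force of order $h$, which is too large, so we drive them by a pressure difference of order $h$.

Section 3 shows that small holes can imitate any nonnegative drag coefficient. Section 4 finds a pressure-driven flow with drag that has a positive density of unstable modes. Section 5 builds a pump from vortices pressed together like a planetary gear. A thin stream passes between the vortices and gains Bernoulli head of order $h$ by viscous friction. Section 6 connects these pieces.

We write $\nabla^\perp=(\partial_2,-\partial_1)$, and $\|\cdot\|$, $(\cdot,\cdot)$ for the $L^2$ norm and inner product.

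## 2. Proof of Theorem 3

Let $\omega=\Delta\psi$, where $u=\nabla^\perp\psi$ is a solution on the attractor. The linearized vorticity equation is
$$\partial_t\theta=\nu\Delta\theta-u\cdot\nabla\theta-T\theta,\qquad T\theta=\nabla\omega\cdot\nabla^\perp\Delta^{-1}\theta.$$
Let $\theta_1,\dots,\theta_N\in H^1$ be mean-zero and $L^2$-orthonormal, and let $P$ project onto their span. Put $e_k=e^{ik\cdot x}/2\pi$ and $p_k=\|Pe_k\|^2\in[0,1]$. Then
$$E:=\sum_j\|\nabla\theta_j\|^2=\sum_k|k|^2p_k\ge cN^2.$$
We compute the trace in the Fourier basis. Since $\|Te_k\|\le\|\nabla\omega\|/|k|$,
$$\Big|\sum_j(T\theta_j,\theta_j)\Big|=\Big|\sum_{k\ne0}(Te_k,Pe_k)\Big|\le\|\nabla\omega\|\sum_{k\neq0}\frac{\sqrt{p_k}}{|k|}\le C\|\nabla\omega\|E^{1/4}.$$
The last step uses $p_k\le1$ for $|k|\le E^{1/4}$ and Cauchy–Schwarz for the other $k$. The $N$-dimensional trace of the linearization is therefore at most
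$$-\nu E+C\|\nabla\omega\|E^{1/4}\le-c\nu N^2+C\nu^{-1/3}\|\nabla\omega\|^{4/3}.$$
By the enstrophy balance, the long-time average of $\|\nabla\omega\|^2$ is at most $\|f\|^2/\nu^2$, uniformly on the attractor. So the averaged trace is at most $\nu(-cN^2+CG^{4/3})$. The volume contraction theorem [CF, T] bounds the dimension in $H^1$, and hence in $L^2$, by $CG^{2/3}$. ∎

## 3. Drag as a limit of no-slip holes

Fix $\nu$ and a bounded domain $\Omega$. A *medium* is an open set $\Omega'\subset\Omega$ with a measurable function $\sigma:\Omega'\to[0,\infty]$. Let $V(\Omega')$ be the $H^1$ closure of the divergence-free test fields, extended by zero. Put
$$V_\sigma=\Big\{v\in V(\Omega'):\int\sigma|v|^2<\infty\Big\},\qquad a(v,\varphi)=\nu(\nabla v,\nabla\varphi)+(\sigma v,\varphi).$$
A *steady state* with force $f$ is a field $u\in V_\sigma$ with $a(u,\varphi)+(u\cdot\nabla u,\varphi)=(f,\varphi)$ for all $\varphi\in V_\sigma$. The linearization $L$ at $u$ acts on the $L^2$ closure of $V_\sigma$ by
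$$-(Lv,\varphi)=a(v,\varphi)+(u\cdot\nabla v+v\cdot\nabla u,\varphi).$$
Its *index* is the number of its eigenvalues with positive real part. We extend its resolvent and semigroup by zero to all of $L^2$.

Let $Sg\in V_\sigma$ solve $a(Sg,\cdot)=(g,\cdot)$. We say that media *converge* if $S_n\to S$ in norm as operators $L^{4/3}\to L^4$. These operators are symmetric and uniformly bounded into $H^1_0(\Omega)$. It therefore suffices that $S_ng\rightharpoonup Sg$ for each $g\in L^2$.

**Lemma 4.** *Suppose that media converge, and that the limit has a steady state $u$ of index $N$ with force $f\in L^2$. Then for large $n$ the $n$-th medium has a steady state of index at least $N$, with force $f_n\to f$ in $L^2$.*

*Proof.* Fix a large $K$. The Galerkin method gives solutions, bounded in $H^1$, of
$$u_n=S_n\big(f+K(u-u_n)-u_n\cdot\nabla u_n\big).$$
Every weak limit $\tilde u$ solves the same equation with $S$. Then $z=\tilde u-u$ satisfies $a(z,z)+(z\cdot\nabla u,z)+K\|z\|^2=0$, and Ladyzhenskaya's inequality gives $z=0$. Hence $f_n=f+K(u-u_n)\to f$.

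For large $\lambda$ the resolvents $(\lambda-L_n)^{-1}$ are uniformly bounded from $L^2$ to $H^1_0$. If $g_n\rightharpoonup g$, the same passage to the limit gives $(\lambda-L_n)^{-1}g_n\to(\lambda-L)^{-1}g$ in $L^2$. So the resolvents converge in norm, and eigenvalues persist with their multiplicities. ∎

The next lemma is a version of the homogenization results of Cioranescu–Murat [CM] and Allaire [A].

**Lemma 5.** *If $\sigma$ has compact support in a disc $O\Subset\Omega$, then $(\Omega,\sigma)$ is a limit of media $(\Omega_n,0)$. Here $\Omega_n$ is $\Omega$ minus finitely many disjoint closed discs in $O$, whose total perimeter tends to zero.*

*Proof.* The media with drag $\min(\sigma,k)$ converge to $(\Omega,\sigma)$ by monotone convergence of forms. Bounded a.e. convergence of drags also implies convergence of media. So we may assume $\sigma\in C_c(O)$.

Tile the plane by squares $Q_j$ of side $4\epsilon$ and centre $x_j$. When $\sigma(x_j)>0$, remove the disc about $x_j$ of radius $a_j=\epsilon e^{-L_j}$, where $L_j=4\pi\nu/(\sigma(x_j)|Q_j|)\ge c\epsilon^{-2}$.

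In coordinates centred at $x_j$, the Stokeslet
$$L_j^{-1}\big(e\log(|x|/a_j)-(e\cdot x)x/|x|^2\big),\qquad e\in\mathbb R^2,$$
solves the Stokes equations for $x\neq0$, with total traction $4\pi\nu e/L_j$ on each circle. Interpolate its stream function on $a_j<|x|<2a_j$ and on $\epsilon<|x|<2\epsilon$. This gives a divergence-free field $w_{j,e}$, equal to $0$ on the hole and to $e$ for $|x|\ge2\epsilon$, with $|\nabla w_{j,e}|\le C|e|/(L_j|x|)$.

Let $v$ be divergence-free and vanish on the hole. Integrate by parts on $2a_j<|x|<\epsilon$ and use the trace and Poincaré inequalities on the two circles:
$$\nu(\nabla w_{j,e},\nabla v)=\sigma(x_j)\int_{Q_j}e\cdot v+O\big(\epsilon^2|e|\,\|\nabla v\|_{L^2(Q_j)}\big).$$
Given a divergence-free test field $\varphi$, take $\varphi+\sum_j(w_{j,\varphi(x_j)}-\varphi(x_j))$. Make it vanish on each hole by a divergence-free correction of $H^1$ norm $O(a_j)$. Testing the equation for $S_\epsilon g$ with this field shows that each weak limit $v$ satisfies $a(v,\varphi)=(g,\varphi)$. ∎

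## 4. A positive density of unstable modes

We use the classical instability of Kolmogorov flow [MS, Y]. There are $\kappa\in(0,1)$ and $R>0$ such that the linearization at $(R\sin y,0)$, with viscosity $1$, has an eigenvalue $\gamma>0$ on fields $e^{i\kappa x}v(y)$ with $v$ of period $2\pi$. For $M\ge2R$ put
$$U=M+R\sin y,\qquad \sigma^0=\frac{R(2-\sin y)}{U}.$$
Since $-U''+\sigma^0U=2R$, the flow $(U,0)$ with drag $\sigma^0$ is driven by a constant pressure gradient.

The mean flow may sweep growing waves out of a bounded region, so their existence does not yet give unstable eigenvalues. We add a weak periodic grating, which couples them to the nonlocal pressure. The mechanism is related to Widom's principle [W] that Toeplitz eigenvalues follow the symbol when the symbol is not analytic.

**Proposition 6.** *Fix a sufficiently large $M$. Let $0\ne\rho\in C_c^\infty(\Omega)$ with $0\le\rho\le1$, and let $\mathcal N\subset\Omega$ be a neighbourhood of its support. On $\Omega/\ell$, with viscosity $1$, let $\sigma_\ell$ be drags and $u_\ell$ divergence-free fields with $\sup_\ell\|\nabla u_\ell\|_\infty<\infty$. Suppose that $u_\ell=(U,0)$ and $\sigma_\ell=\sigma^0$ on $\mathcal N/\ell$. Put*
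$$b_\ell=\rho(\ell\,\cdot)\,\frac{R\cos\kappa x}{U}.$$
*Then there is $c>0$ such that, for every small $\ell$ and some $\varepsilon\in[-1,1]$, the linearization at $u_\ell$ with drag $\sigma_\ell+\varepsilon b_\ell$ has index at least $c\ell^{-2}$.*

*Proof.* Suppose that along a sequence $\ell\to0$ all these indices are at most $N_\ell=o(\ell^{-2})$.

**Step 1: a holomorphic extension.** Let $T_\varepsilon(t)$ be the semigroup, for complex $|\varepsilon|\le2$. Orthonormal fields in $H_0^1(\Omega/\ell)$ satisfy $\sum_{i\le j}\|\nabla\varphi_i\|^2\ge c\ell^2j^2$. Liouville's formula for $j$-dimensional volumes then bounds the singular values and the trace norm:
$$s_j(T_\varepsilon(t))\le e^{t(C-c\ell^2j)},\qquad \|T_\varepsilon(t)\|_{\mathrm{tr}}\le C\ell^{-2}e^{Ct}/t.$$
Let $t\ge1$. The function $\Phi(\varepsilon)=\ell^2\operatorname{Tr}T_\varepsilon(t)$ is holomorphic and bounded by $Ce^{Ct}$. By Lidskii's theorem, and Weyl's inequality applied to $T_\varepsilon(1)$,
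$$|\Phi(\varepsilon)|\le C+\ell^2N_\ell e^{Ct}\qquad(-1\le\varepsilon\le1).$$
A Taylor polynomial of degree $O(t)$ approximates $\Phi$ within $1$ on $[-1,1]$. Markov's inequality for polynomials, used twice, gives $|\Phi''(0)|\le Ct^4(1+\ell^2N_\ell e^{Ct})$.

By Duhamel's formula, $\Phi''(0)=tS_\ell(t)$, where
$$S_\ell(t)=\ell^2\int_0^t\operatorname{Tr}\big(b_\ell T_0(s)b_\ell T_0(t-s)\big)\,ds.$$
Also $|S_\ell(t)|\le Ce^{Ct}$ for all $t>0$. A subsequence of $S_\ell$ thus has a local weak-$*$ limit bounded by $C(1+t)^3$. Let $\mathcal R_\ell$ be the resolvent at $\lambda$ for $\varepsilon=0$. Taking Laplace transforms, we find that
$$\lim\ \ell^2\operatorname{Tr}(\mathcal R_\ell b_\ell\mathcal R_\ell b_\ell), \tag{3}$$
defined for large real $\lambda$, extends holomorphically to $\operatorname{Re}\lambda>0$.

**Step 2: identification of (3).** Tile the plane by period cells of size $(2\pi/\kappa)\times2\pi$. Let $P_m$ project onto the first $m$ Neumann modes in every cell. By Lax–Milgram, $\mathcal R_\ell$ is uniformly bounded from $H^{-1}$ to $H_0^1$. Hence $s_j(\mathcal R_\ell)\le C/(1+\ell^2j)$ and $\|(1-P_m)\mathcal R_\ell\|\le Cm^{-1/2}$. In Hilbert–Schmidt norm this gives
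$$\|\mathcal R_\ell\|_{HS}\le C\ell^{-1},\qquad\|(1-P_m)\mathcal R_\ell\|_{HS}\le C\ell^{-1}m^{-1/4}.$$
So inserting $P_m$ in the trace changes (3) by $O(m^{-1/4})$.

Translate any sequence of cells meeting $\operatorname{supp}b_\ell$ to the origin. The coefficients then equal the periodic ones on discs exhausting $\mathbb R^2$. So $\mathcal R_\ell g$ converges weakly in $H^1$ to $\mathcal Rg$, where $\mathcal R$ is the whole-plane resolvent for $(U,0)$ and $\sigma^0$. The energies $\operatorname{Re}(g,\mathcal R_\ell g)$ converge and have pointwise coercive densities, so the convergence is strong in $L^2$.

Sum over cells and let $m\to\infty$. We find that (3) equals $\int\rho^2$ times the trace per unit area of $\mathcal Rb\mathcal Rb$, where $b=R\cos(\kappa x)/U$.

We express this trace in Bloch variables. For $k=(\xi,\eta)$ with $|\eta|\le\frac12$, and $n\in\mathbb Z$, put
$$m_n=\xi^2+(\eta+n)^2,\qquad e_n=(-\eta-n,\xi)/\sqrt{m_n}.$$
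Define $E:\ell^2(\mathbb Z)\to L^2(\mathbb T;\mathbb C^2)$ by $Ec=\sum c_ne_ne^{iny}$, and put $E'g=(e_n\cdot\hat g_n)_n$. The fibres of $\mathcal R$ are
$$r(\lambda,k)=E\big(\lambda+iM\xi-A_M(k)\big)^{-1}E',$$
$$A_M(k)=-\operatorname{diag}(m_n)-E'\Big(i\xi R\sin y+\begin{pmatrix}0&R\cos y\\0&0\end{pmatrix}+\sigma^0\Big)E.$$
With $\beta=M/U$ and $k_0=(\kappa,0)$, (3) is a positive multiple of
$$I(\lambda)=\int_{-1/2}^{1/2}\int_{\mathbb R}\operatorname{Tr}\big(r(\lambda,k+k_0)\,\beta\,r(\lambda,k)\,\beta\big)\,d\xi\,d\eta.$$
We reach a contradiction by finding a singularity of $I$ in $\operatorname{Re}\lambda>0$.

**Step 3: the Kolmogorov eigenvalue.** As $M\to\infty$, we have $\sigma^0\to0$ and $\beta\to1$ uniformly, and $A_M(k_0)$ tends to the Kolmogorov operator $A$. The inviscid part of $A$ conserves enstrophy minus energy, $q(c)=\sum(m_n-1)|c_n|^2$. Along nonzero orbits of $e^{t(A+1)}$,
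$$\dot q=-2\sum(m_n-1)^2|c_n|^2<0.$$
Hence no eigenvalue has real part $-1$. Moreover $q$ is negative definite on the spectral subspace for $\operatorname{Re}\lambda>-1$, and nonnegative on the complementary one.

Only the coefficient $m_0-1$ of $q$ is negative. So $\gamma$ is simple, it is the only eigenvalue with real part above $-1$, and its eigenvector has $c_0\ne0$. Its Riesz projection $\Pi$ does not annihilate the zeroth basis vector, on which $q<0$. Therefore the matrix entry $\Pi_{00}$ is nonzero.

For large $M$ and small complex $k$, the operator $A_M(k_0+k)$ has exactly one eigenvalue $\gamma_M(k)$ with real part above $\gamma/2$. It is simple and holomorphic in $k$, its derivatives are bounded uniformly in $M$, and $\gamma_M(0)\to\gamma$. Put
$$\lambda_0=\gamma_M(0)-iM\kappa.$$

**Step 4: the singularity.** For large $\operatorname{Re}\lambda$ and each $\eta\ne0$, move the $\xi$ contour to
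$$\xi=s-i\vartheta,\qquad\vartheta=\tfrac12\min\{|(s,\eta)|,\,|(s+\kappa,\eta)|,\,1\},\qquad s\in\mathbb R.$$
During this deformation, in both factors, $\operatorname{Re}m_n$ stays at least $\frac34$ of its original value. So the $e_n$ remain holomorphic and bounded. For unit vectors $c$, with $C$ independent of $M$,
$$-\operatorname{Re}(A_Mc,c)\ge\tfrac12\sum(\operatorname{Re}m_n)|c_n|^2-C,\qquad|\operatorname{Im}(A_Mc,c)|\le C(1+|s|). \tag{4}$$
The Hilbert–Schmidt norms of both factors are $O((1+|s|)^{-3/2})$, which justifies the deformation.

Now let $\lambda=\lambda_0+z$ with $z\ge0$. Where $M\vartheta\ge C+1$, both factors are regular in $z$, by the first bound in (4). Elsewhere, $k$ is within $O(1/M)$ of $0$ or of $-k_0$. A factor whose wavevector is near $0$ or $-k_0$ is regular by the second bound, because its spectral parameter has imaginary part below $-M\kappa/2$.

The only remaining factor is $r(\lambda,k_0+k)$ with $|k|=O(1/M)$. Up to a regular term it equals $\Pi_M(k)/\mathsf d$, where $\Pi_M(k)$ is the rank-one spectral projection on $L^2(\mathbb T;\mathbb C^2)$ and
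$$\mathsf d=z+iM\xi+\gamma_M(0)-\gamma_M(k),\qquad\operatorname{Re}\mathsf d\ge z+cM|k|.$$
Thus the deformed integral continues $I$ along the ray $z>0$. As $z\downarrow0$,
$$I''(\lambda_0+z)=2\iint_{|k|=O(1/M)}\frac{\operatorname{Tr}\big(\Pi_M(k)\beta\,r(\lambda,k)\beta\big)}{\mathsf d^3}\,d\xi\,d\eta+O(\log(1/z)).$$
Replace $k$ by $zk/M$, and let $\Gamma$ be the cone $\xi=s-\frac i2|(s,\eta)|$, $(s,\eta)\in\mathbb R^2$. Dominated convergence gives
$$\lim_{z\downarrow0}zI''(\lambda_0+z)=\frac2{M^2}\iint_\Gamma\frac{\tau_M(k)\,d\xi\,d\eta}{(1+i\xi-M^{-1}\nabla\gamma_M(0)\cdot k)^3}, \tag{5}$$
where $\tau_M(k)=\lim_{t\downarrow0}\operatorname{Tr}\big(\Pi_M(0)\beta\,r(\lambda_0,tk)\beta\big)$.

As $M\to\infty$, the operator $\lambda_0\lim_{t\downarrow0}r(\lambda_0,tk)$ converges boundedly and strongly to $\lim_{t\downarrow0}EE'(tk)$. Only the $n=0$ block of this limit depends on $k$, and $e_0(k_0)=(0,1)$. Hence, boundedly on $\Gamma$,
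$$\lambda_0\tau_M(k)\longrightarrow \text{const}-\Pi_{00}\frac{\eta^2}{\xi^2+\eta^2}.$$
For fixed $\eta\neq0$, residues give
$$\int\frac{d\xi}{(1+i\xi)^3}=0,\qquad\int\frac{\eta^2\,d\xi}{(\xi^2+\eta^2)(1+i\xi)^3}=\frac{\pi|\eta|}{(1+|\eta|)^3}.$$
So $M^2\lambda_0$ times (5) tends to $-2\pi\Pi_{00}\ne0$. For large $M$, $I''$ is therefore unbounded near $\lambda_0$. Since $\operatorname{Re}\lambda_0>0$, this contradicts Step 1. ∎

## 5. The pump

We work in the disc $\mathbb D=\{|x|<5\}$. All scalar functions in this section are even under $x\mapsto-x$.

### 5.1. The reference vortices

The radial function
$$q_b(r)=\frac{r^2-b^2}4-\frac{b^2}2\log\frac rb$$
has Laplacian $1$, has a double zero at $r=b$, and is positive elsewhere. Choose radial $C^{1,1}$ functions $w,W$ as follows.

- $w=0$ for $r\ge1$. On the closed unit disc $w$ is smooth and less than $\frac12$, with $w'<0$ on $(0,1)$. It is quadratic near $0$ and equals $q_1$ near $r=1$.
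- $W=0$ for $r\le3$ and $W=1$ for $r\ge4$. On $[3,4]$ it is smooth, with $W'>0$ inside. It equals $q_3$ near $3$ and $1-q_4$ near $4$.

For small $\delta>0$ and $|a|\le2\delta$, put $w_\delta(x)=(1+\delta)^2w(x/(1+\delta))$ and
$$\Psi=w+W-w_\delta(\cdot-(2+a,0))-w_\delta(\cdot+(2+a,0)).$$
Let $\Psi_*$ be the case $\delta=a=0$. Its vortices are the *sun* $|x|<1$, two *planets* $|x\mp(2,0)|<1$, and the *ring* $3<|x|<4$. Between them lie two open *gaps*. In $\Psi$, each planet overlaps the sun by $\delta-a$ and the ring by $\delta+a$.

Fix a smooth radial cutoff $\zeta$, equal to $1$ for $r\le\frac32$ and to $0$ for $r\ge\frac52$. Call $N(x,s)$ *admissible* if $N=\zeta(x)g_1(s)+(1-\zeta(x))g_2(s)$, where $g_1,g_2\in C_c^\infty(\mathbb R\setminus\{0\})$ agree for $s<0$. The radial profiles are monotone. So there is an admissible $N^\delta$, smooth in $\delta$, with
$$\Delta\Psi=\operatorname{sgn}\Psi+1+\operatorname{sgn}(\Psi-1)+N^\delta(x,\Psi)+e. \tag{6}$$
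Here $\operatorname{sgn}0=0$, and $N^\delta=-2$ for $s$ near $1$ and $r\ge\frac52$. The error $e$ is bounded and supported in the overlaps, which have area $O(\delta^{3/2})$. Hence $\|e\|_{H^{-1}}\le C\delta^{7/5}$.

On even functions that lie in $H^1_0$ of each reference vortex, consider
$$Q(v)=\int|\nabla v|^2+\partial_sN^0(x,\Psi_*)v^2.$$
The one-signed functions $w'$ and $W'$ are zero-energy ground states in angular mode $1$. Thus $Q\ge0$ on all nonradial modes. By evenness, its only null directions there are translations of the planets.

Let $Z_1,Z_2$ be even functions which in $x_1>0$ are multiples of the two first derivatives of a small radial bump at $(2,0)$. Normalize them by
$$\int_{x_1>0}Z_i\,\partial_j\Psi_*=\delta_{ij}.$$
Choose admissible $N_3,N_4,\dots$, vanishing near $s=1$, so that the functions $Z_i=N_i(x,\Psi_*)$ span an $L^2$-dense subspace of the radial modes. For some $m$ and $K$,
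$$Q(v)+K\sum_{i=1}^m(v,Z_i)^2>0\qquad(v\ne0). \tag{7}$$
Otherwise, letting $m=K\to\infty$ and normalizing in $L^2$, we would find $v\ne0$ orthogonal to every $Z_i$ with $Q(v)\le0$. This is impossible. Fix $m$ and $K$.

At the tangency points $(1,0)$ and $(3,0)$, use the positively oriented coordinates
$$(X,Y)=(x_2,\,1-x_1)\quad\text{and}\quad(X,Y)=(-x_2,\,x_1-3),$$
respectively. The rectangles $\{|X|<8d,\ |Y|<d\}$ and their images under $x\mapsto -x$ are the *sun necks* and *ring necks*. The flow $\nabla^\perp\Psi_*$ passes through them in the direction of increasing $X$.

Let $\theta_*$ be the bounded harmonic function in the gaps that equals $1$ on the arcs of the sun and ring, and $-1$ on those of the planets. Inversion at a tangency point maps a cusp to a half-strip. There $\theta_*$ is affine up to an exponentially decaying error. We can therefore fix $d$ so small that in each neck:

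- $N^\delta,N_3,\dots,N_m$ vanish near the range of $\Psi_*$, and $Z_1=Z_2=0$;
- $\partial_e\Psi_*\ge\max(|\Psi_*|,|\nabla\Psi_*|^2)$ for all directions $e=(e_1,1)$ with $|e_1|\le2$;
- the gaps lie in $|Y|<d/100$, and in them $\partial_Y\theta_*\ge1+2|\partial_X\theta_*|$.

We also arrange that $|\theta_*(X,0)|<\frac18$ in the sun necks.

### 5.2. The layer between the vortices

Fix an even convex $B\in C^4(\mathbb R)$ with $B'=c(s-1)_+^4$ on $[0,2]$, $B''>0$ on $(1,4)$, and $B'=1$ on $[4,\infty)$. Fix smooth even functions $0\le E\le D$, supported in $[-3,3]$, such that:

- $D$ is a positive constant on $[-2,2]$ and is nonincreasing on $[0,\infty)$;
- $E''<0$ on $[-2,2]$;
- $2|D''|+|E''|\le B''/2$ on $[2,3]$.

For a closed interval $I\subset(-d/20,d/20)$, a *pump profile* is a smooth function
$$P(X,s)=\chi(X)D(s)-\tilde\chi(X)E(s)$$
of the following kind. Before $I$, $(\chi,\tilde\chi)=(0,0)$. Across $I$ this pair moves monotonically along the segments
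$$(0,0)\to(0,1)\to(2,1)\to(1,0).$$
It stays at $(1,0)$ until $X=d$. On $[d,2d]$, $\chi$ decreases to $0$ in a way independent of $I$. Afterwards $P=0$.

Let $P_1,P_2$ be convex combinations of finitely many pump profiles, and let $t\in[0,1]$. Define
$$H(x,s)=\begin{cases}B(s)+tP_1(X,s)&\text{in the sun necks},\\ B(s)+(1-t)P_2(X,s)&\text{in the ring necks},\\ B(s)&\text{elsewhere}.\end{cases}$$
To make $H$ smooth in $x$, multiply $P_1,P_2$ by a cutoff in $Y$ equal to $1$ for $|Y|\le d/2$. The solutions below have $|s|>3$ where this cutoff varies, so we suppress it. Then
$$H_{ss}\ge\tfrac12B'',\qquad |H_s|\le1,\qquad H_s=\operatorname{sgn}s\ \text{ for }|s|\ge4,\qquad H_X\le C_PH_{ss}, \tag{8}$$
where $C_P$ depends on the finite list of profiles. For the last inequality, note that a profile increases in $X$ only on the middle segment, where $\tilde\chi=1$.

For $0<h\le\delta^3$ we seek $\psi=\Psi+v$, with $v\in H_0^1(\mathbb D)$ and $\mu_i=K(v,Z_i)$, such that
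$$\Delta\psi=H_s\Big(x,\frac\psi h\Big)+1+B'\Big(\frac{\psi-1}h\Big)+N^\delta(x,\psi)+\sum_{i=3}^m\mu_iN_i(x,\psi)+\mu_1Z_1+\mu_2Z_2. \tag{9}$$
The last two terms are artificial. The parameters $a$ and $t$ will remove them, by balancing force and torque. Let
$$\mathfrak B=\{v\in L^2(\mathbb D)\text{ even}:\|v\|\le\delta^{4/3}\},$$
and write $[\,\cdot\,]_J$ for projection onto an interval $J$.

**Lemma 7.** *Let $\delta$ be small and $0<h\le\delta^3$. Let $P_1,P_2$ depend on $(v,a)\in\mathfrak B\times[-2\delta,2\delta]$ through arbitrary continuous weights. Then (9) has a solution with $v\in\mathfrak B$ and*
$$a=[a-\mu_1]_{[-2\delta,2\delta]},\qquad t=[t+\mu_2]_{[0,1]}. \tag{10}$$

*Proof.* Given $(\tilde v,a,t)$ with $\tilde v\in\mathfrak B$, compute $H$ and the $\mu_i$ from these data. Add $K_1(v-\tilde v)$ to the right side of (9). For a large fixed $K_1$ the resulting equation is strictly monotone. Its solution $v$ depends continuously and compactly on the data.

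Retract $v$ radially onto $\mathfrak B$, and update $a,t$ by the right sides of (10). Schauder's theorem gives a fixed point, with $\tilde v=\tau v$ for some $0<\tau\le1$. It remains to exclude $\|v\|>\delta^{4/3}$.

By (8),
$$\big(H_s(x,\psi/h)-\operatorname{sgn}\Psi\big)v\ge|v|\mathbf 1_{\{\Psi=0\}}-4h,$$
and the analogous inequality holds at level $1$. Subtract (6) and test with $v$:
$$\begin{aligned}\|\nabla v\|^2&+\int_{\{\Psi=0\text{ or }1\}}|v|+\big(N^\delta(x,\psi)-N^\delta(x,\Psi),v\big)+\sum_{i=1}^2\mu_i(Z_i,v)\\&+\sum_{i=3}^m\mu_i(N_i(x,\psi),v)+K_1(v-\tilde v,v)\le C\delta^{7/5}\|\nabla v\|+Ch.\end{aligned}$$
In particular $\|v\|_{H^1}\le C\delta^{4/3}$. The constants do not depend on the profiles.

Suppose that $\|v\|>\delta^{4/3}$ along a sequence $\delta\to0$, and divide by $\|v\|^2$. A subsequence of $v/\|v\|$ converges weakly in $H^1$ to some $V$ with $\|V\|=1$. The second term forces $V=0$ outside the reference vortices. In the limit,
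$$Q(V)+\tau K\sum(V,Z_i)^2+K_1(1-\tau)\le0.$$
This contradicts (7) if $K_1\ge K\sum\|Z_i\|^2$. ∎

We also consider (9) with $h=0$. Then the terms $H_s$ and $B'$ are replaced by selections of the multivalued signs of $\psi$ and $\psi-1$.

In the rest of this section, $o(1)$ refers to $\delta\to0$, uniformly over $0\le h\le\delta^3$ and over solutions with $v\in\mathfrak B$. These solutions have uniformly bounded Laplacians, so $\psi=\Psi_*+o(1)$ in $C^1$. Moreover,
$$\{\pm\psi>4h\}\ \text{ lies within distance }o(1)\text{ of }\ \{\pm\Psi_*>0\}. \tag{11}$$
Indeed, suppose $\psi\le o(1)$ on a disc of fixed radius about $x_0$. There $\Delta\psi=1$ on $\{\psi>4h\}$. So $\psi-4h-|x-x_0|^2/8$ has no positive maximum, and $\psi(x_0)\le4h$. The other sign is the same. This argument also gives $|\psi-1|\le4h$ for $|x|\ge\frac92$.

### 5.3. The vortices are in contact

Let $\mathcal S_\delta$ be the set of $(v,a)\in\mathfrak B\times[-2\delta,2\delta]$ that solve (9) with $h=0$ and the first equation of (10). It is compact in $C^1\times\mathbb R$. A *contact point* is a point where $\psi=0$ and $\nabla\psi\ne0$. By (11), all contact points are within $o(1)$ of the tangency points.

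**Lemma 8.** *For small $\delta$, every element of $\mathcal S_\delta$ has $|a|<2\delta$ and has a contact point in every neck. In the necks shrunk by a factor $2$, $\psi_Y\ge0$.*

*Proof. Monotonicity.* This is the directional monotonicity argument for obstacle problems; see [PSU]. In a neck, $\Delta\psi=\operatorname{sgn}\psi$ and $|\psi|-\psi_Y\le o(1)$. Suppose $|\psi|-\psi_Y>0$ at a point $x_0$ of the shrunken neck. Then $|\psi|-\psi_Y-|x-x_0|^2/8$ has a positive interior maximum. At that point either $\psi\ne0$ or $\psi_Y<0$. In both cases $\Delta|\psi|\ge1$ and $\Delta\psi_Y\le0$ nearby, as distributions. This is a contradiction.

*Barriers.* Take a thin fixed collar about the boundary of the sun. Near its inner circle $v$ is harmonic, so $|v|\le C\delta^{4/3}$ there. On its outer circle $\psi\le0$, by (11). Comparison gives
$$\psi\le q_b\mathbf 1_{\{r<b\}}\quad\text{in the collar},\qquad b=1+C'\delta^{4/3}.$$
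The same argument applies to the ring and to the planets of $\Psi$. Thus each phase extends at most $O(\delta^{4/3})$ beyond the corresponding vortex of $\Psi$. So there is no sun contact if $a=2\delta$, and no ring contact if $a=-2\delta$.

Suppose there is no contact point at all. Then $\nabla\psi=0$ on $\{\psi=0\}$, so $\Delta\psi_\pm\le1$ in the respective collars. Comparison from below, with $b=1-C'\delta^{4/3}$ for the sun, shows that each phase fills its vortex up to a margin $O(\delta^{4/3})$. This is impossible, because one of the overlaps $\delta\pm a$ is at least $\delta$. So some contact point exists.

*Force balance.* Multiply (9) by the angular derivative $\partial_\phi\psi=x_1\partial_2\psi-x_2\partial_1\psi$ and integrate. Only the last two terms contribute, and
$$o(1)\mu_1+(4+o(1))\mu_2=0.$$
Next multiply by $\min(1,\psi_-/\epsilon)\,\partial_1\psi$ and integrate over $x_1>0$. Functions of $\psi$ alone contribute nothing. For small $\epsilon$ we get
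$$\frac1{2\epsilon}\int_{\{-\epsilon<\psi<0,\ x_1>0\}}|\nabla\psi|^2\,\partial_1\psi=(1+o(1))\mu_1.$$
Testing with $\min(1,\psi_-/\epsilon)$ shows that $\epsilon^{-1}\int_{\{-\epsilon<\psi<0\}}|\nabla\psi|^2$ is bounded. A compact set without contact points therefore contributes nothing as $\epsilon\to0$. Passing to a subsequence, and using monotonicity and the coarea formula, we obtain
$$F_{\rm ring}-F_{\rm sun}=(1+o(1))\mu_1.$$
Each $F$ is nonnegative, and is positive exactly when its neck contains a contact point.

If $a=2\delta$, then $F_{\rm sun}=0<F_{\rm ring}$. So $\mu_1>0$, contrary to (10). The case $a=-2\delta$ is excluded in the same way. Hence $|a|<2\delta$ and $\mu_1=0$, and so $F_{\rm sun}=F_{\rm ring}>0$. ∎

We now choose the profiles. By Lemma 8, each element of $\mathcal S_\delta$ has, in each neck, an interval $I$ within $o(1)$ of $X=0$ and a constant $c>0$ such that
$$\psi_Y\ge c\quad\text{on }\{X\in I,\ |\psi|\le c\}. \tag{12}$$
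With a smaller $c$, this persists under $C^1$-small changes of $\psi$. For solutions of (9), closeness of $(v,a)$ in $L^2\times\mathbb R$ implies closeness of $\psi$ in $C^1$.

Cover $\mathcal S_\delta$ by finitely many such neighbourhoods and choose pump profiles on the corresponding intervals. Define $P_1,P_2$ by a subordinate partition of unity. Away from $\mathcal S_\delta$, use any profile with $I\subset[-\delta,\delta]$.

For fixed $\delta$, the solutions of Lemma 7 approach $\mathcal S_\delta$ as $h\to0$. Thus, for small $h$, (12) holds for every profile with nonzero weight. Also $|a|<2\delta$, and therefore $\mu_1=0$.

### 5.4. The flow in the gaps

**Lemma 9.** *Consider the solutions just constructed, with $0<h\le\delta^3$.*

*(a) On each compact subset of the gaps, $\theta=\psi/h$ is harmonic for small $\delta$ and converges to $\theta_*$ as $\delta\to0$.*

*(b) For small $\delta$, in each neck, $|\psi_X|<\psi_Y$ on $\{d/8\le X\le5d,\ |\psi|\le3h\}$.*

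*Proof.* The pump intervals shrink to the tangency points. Away from those points and near the gaps,
$$h\Delta\theta=B'(\theta)+\hat\chi D'(\theta),$$
where $\hat\chi\in[0,1]$ is $t\chi$, $(1-t)\chi$ or $0$. If $|\theta|\le4$ on a disc of radius $r$, then $y=(|\theta|-1)_+$ satisfies $h\Delta y\ge cy^4$. The Keller–Osserman estimate gives
$$y^3\le Ch/r^2\quad\text{at the centre}. \tag{13}$$
(Compare with a multiple of $(r^2-|x-x_0|^2)^{-2/3}$.)

(a) By (11) and (13), $|\theta|\le1+o(1)$ on compact subsets of the gaps. The functions $(1-\theta)_+$ and $(1+\theta)_+$ are subharmonic. By (11) and Caccioppoli's inequality, the first is locally bounded in $H^1$ in the gaps and across the open arcs of the sun and ring. It tends to zero inside those vortices. The second has the same properties for the planets.

Every limit of $\theta$ is thus bounded and harmonic, with the boundary values of $\theta_*$, so it equals $\theta_*$. The sub-mean-value inequality now gives $|\theta|<1$ on compact subsets. There $\theta$ is harmonic.

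(b) Each step below is carried out on a slightly smaller $X$-interval than the one before, starting from $[d/16,7d]$.

*Step 1: blow-up.* Let $\delta\to0$, and take points $x_\delta$ with $|\psi(x_\delta)|\le4h$. By (11), after passing to a subsequence, $\theta\ge-4$ or $\theta\le4$ on a fixed disc about $x_\delta$. Consider the first case; the other is symmetric.

The functions $\theta(x_\delta+\sqrt h\,\cdot)$ have bounded Laplacians, so Harnack's inequality bounds them locally. A subsequence converges in $C^2_{\rm loc}$ to an entire solution of $\Delta\Theta=B'(\Theta)+\hat\chi_\infty D'(\Theta)$, with $\hat\chi_\infty$ constant. The bounded subharmonic function $(1-\Theta)_+$ is constant. So either $\Theta$ is constant or $\Theta\ge1$. In the latter case the gradient estimate for nonnegative functions with bounded Laplacian gives $|\nabla\Theta|^2\le C(\Theta-1)$. Hence, for each $\epsilon\in(0,1)$,
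$$|\nabla\psi|\le(C\sqrt\epsilon+o(1))\sqrt h\quad\text{on }\{|\theta|\le1+\epsilon\}. \tag{14}$$

*Step 2: monotonicity where $2\le|\theta|\le3$.* Write the equation as $\Delta\psi=F(X,\psi)$. Then $F_\psi\ge0$ and $|F_X|\le ChF_\psi$. For $e=(\pm2,1)$, the function $\Phi=|\nabla\psi|^2-\partial_e\psi$ satisfies $\Phi\le o(1)$ and
$$\Delta\Phi\ge F^2+F_\psi(\Phi-Ch).$$
On $\{|\theta|\ge1+\epsilon\}$ we have $F^2\ge c_\epsilon>0$. A positive maximum of $\Phi-c_\epsilon|x-x_0|^2/8$ on a fixed disc about $x_0$ is interior. At such a maximum, $\Phi\le Ch$ or $|\theta|\le1+\epsilon$. By (14), and since $\epsilon$ is arbitrary, $\partial_e\psi\ge-o(\sqrt h)$.

A blow-up limit at points with $2\le|\theta|\le3$ therefore satisfies $2|\Theta_X|\le\Theta_Y$. It is not constant, so $\Theta_Y>0$ by the strong maximum principle. This proves (b) where $2\le|\theta|\le3$. In particular, the level sets $\theta=\pm2$ are $1$-Lipschitz graphs over $X$. By (a) they converge to the arcs of the gap.

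*Step 3: between the graphs.* We use an iteration in the style of De Silva and Savin [DS]. Let $y=\partial_e\psi$ with $e=(\pm1,1)$, and let $r(x)$ be the vertical distance to the nearer graph. By (13) and the interior gradient estimate,
$$\Delta y=Vy,\qquad0\le V\le C/r(x)^2,\qquad|y|\le Ch/r(x).$$
We know that $y>0$ on the graphs, and that $y\ge h/2$ on compact subsets of the gap. So $y_-$, extended by zero across the graphs, is subharmonic and supported where $r(x)=o(1)$. Hence $\int y_-^{1/2}=o(\sqrt h)$. The sub-mean-value inequality with exponent $\frac12$ gives $y_-=o(h)$.

Fix $X_0$ and one of the graphs. Let $\mathcal C_b$ be the adjacent box $\{|X-X_0|<b,\ 0<r(x)<b\}$. For a small fixed $\epsilon$, consider the property
$$y\ge-A\ \text{ in }\mathcal C_b,\qquad y\ge A\ \text{ in }\mathcal C_b\cap\{r\ge\epsilon b\}. \tag{15}$$
For small $\delta$ it holds with a fixed small $b$ and $A=h/2$.

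Assume (15). The sub-mean-value inequality gives $y_-\le C\epsilon A$ in $\mathcal C_{3b/4}$. Let $\hat y$ solve $\Delta\hat y=V\hat y$ there, with boundary values $y_-$. Then $0\le\hat y\le C\epsilon A$ and $y+\hat y\ge0$. Apply Harnack's inequality to $y+\hat y$ between $r=\epsilon b$ and $r=\epsilon b/2$. It gives
$$y\ge(c-C\epsilon)A\quad\text{on }\mathcal C_{b/2}\cap\{r\ge\epsilon b/2\},$$
with $c$ independent of $\epsilon$. For small $\epsilon$, (15) thus holds with $(b/2,cA/2)$ in place of $(b,A)$. Iterating gives $y>0$ on the line $X=X_0$. ∎

### 5.5. Torque balance

Fix a small $\delta$. From now on constants may depend on $\delta$, and $h\to0$.

Multiply (9) by $\partial_\phi\psi$ and integrate, using $\mu_1=0$:
$$\frac{\mu_2}h\int Z_2\,\partial_\phi\psi=\int(\partial_\phi H)(x,\psi/h)\,dx=-t\tau_1+(1-t)\tau_2+O(h).$$
The integral on the left is close to $4$. The pump intervals contribute $O(h)$, because by (12) the set $\{|\psi|\le3h\}$ over them has area $O(h)$. The numbers $\tau_1,\tau_2$ are the integrals of $|x_1\chi'(X)|D(\psi/h)$ over $d\le X\le2d$ in the sun and ring necks. They enter with opposite signs because $\partial_\phi X$ has opposite signs in the two kinds of neck. By Lemma 9(a), they lie between two positive constants.

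Thus $t=0$ would give $\mu_2>0$, and $t=1$ would give $\mu_2<0$. Both contradict (10). We conclude that, for all small $h$,
$$\mu_1=\mu_2=0,\qquad t\ge c>0. \tag{16}$$

Equation (9) now reads $\Delta\psi=F(x,\psi)$. Uniformly in $h$, $F$ is bounded, Lipschitz in $x$, and satisfies $F_\psi\ge-C$. Shahgholian's theorem [S] states that bounded solutions of such an equation have interior $C^{1,1}$ bounds depending only on these constants and on the bound for the solution.

In $|x|\ge\frac92$, the function $|\psi-1|$ is subharmonic, at most $4h$, and zero on $\partial\mathbb D$. So in a fixed collar of $\partial\mathbb D$ it is at most $h$, and there $\psi-1$ is harmonic. Altogether,
$$\|D^2\psi\|_{L^\infty(\mathbb D)}\le C. \tag{17}$$

## 6. Proofs of Theorem 1 and Corollary 2

By scaling, assume $O=\{|x|<6\}$. Put $\nu=\Lambda h^2$, with $\Lambda$ a large constant. We construct a compactly supported $C^2$ velocity $u$, a drag $\sigma$ and a Lipschitz pressure $p$. They will satisfy $u=0$ on $\{\sigma=\infty\}$, and
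$$f:=-\nu\Delta u+u\cdot\nabla u+\sigma u+\nabla p=O(h^2)\quad\text{on }\{\sigma<\infty\}. \tag{18}$$
Then $u$ is a steady state of the medium $(\Omega,\sigma)$.

Start with
$$u=\nabla^\perp\psi,\qquad p=\mathcal H-\tfrac12|u|^2,\qquad\sigma=\nu(F_\psi)_++\sigma_1,$$
where $\mathcal H$ and $\sigma_1$ are to be chosen. We have $\Delta u=F_\psi u+O(1)$ and $u\cdot\nabla u=\frac12\nabla|u|^2-\Delta\psi\,\nabla\psi$. So (18) reduces to
$$\nabla\mathcal H-\Delta\psi\,\nabla\psi+\sigma_1u=O(h^2). \tag{19}$$

Let $\mathcal H_0$ be $hH(x,\psi/h)$ plus the primitive, from $0$ to $\psi$, of the other terms of $F$. By (11), the $x$-dependence of the admissible nonlinearities contributes nothing to $\nabla\mathcal H_0$. Hence
$$\nabla\mathcal H_0-\Delta\psi\,\nabla\psi=hH_X\nabla X.$$
This vanishes except over the pump intervals and over $d\le X\le2d$. We take $\mathcal H=\mathcal H_0$ and $\sigma_1=0$, with the following changes.

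**Step 1: the pumps.** Over the pump intervals, where $|\psi|\le3h$, (12) lets us write
$$\nabla X=\frac{\psi_Y\,u+\psi_X\nabla\psi}{|\nabla\psi|^2}.$$
Cancel the first component by setting $\sigma_1=-hH_X\psi_Y/|\nabla\psi|^2$. Here $\nu F_\psi=\Lambda hH_{ss}$. So (8) and (12) give $\sigma\ge0$ once $\Lambda$ is large. Fix such a $\Lambda$.

For the second component, treat each profile with nonzero weight separately. Let $j(X,s)$ be its contribution to $H_X$ over its interval, and put $J=\int_{-\infty}^sj\,ds$. Let $\varkappa$ be a fixed cutoff, equal to $1$ near $0$ and supported in the range allowed by (12). By (17),
$$\nabla\Big(h^2J(X,\psi/h)\,\varkappa(\psi)\frac{\psi_X}{|\nabla\psi|^2}\Big)=h\,j\,\frac{\psi_X\nabla\psi}{|\nabla\psi|^2}+O(h^2).$$
Subtracting these potentials from $\mathcal H_0$ gives (19) over the pump intervals.

**Step 2: the fall in head.** By Lemma 9(b), the gradient line of $\psi$ through any point of $\{d/4\le X\le4d,\ |\psi|\le3h\}$ runs from level $-3h$ to level $3h$. Along it, $X$ changes by less than $d/10$. On the two sides $\pm\psi>0$, define
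$$\mathcal H(x)=hB(3)+\int_{\pm3h}^{\psi(x)}\Delta\psi\,d\psi,$$
integrating along this line. This equals $\mathcal H_0$ on $|\psi|=3h$ and outside $d/2<X<3d$.

The vector $\nabla\mathcal H-\Delta\psi\,\nabla\psi$ is orthogonal to $\nabla\psi$. So it equals $-\sigma_1u$ for some scalar $\sigma_1$, and (19) holds exactly. In this region $\Delta\psi=B'(\theta)+\hat\chi(X)D'(\theta)$, where $\hat\chi$ is nonincreasing and $\theta D'(\theta)\le0$. Gradient lines do not cross, and $X$ increases along the flow. Thus $\mathcal H$ is nonincreasing along the flow, which means $\sigma_1\ge0$.

**Step 3: walls and a straight channel.** The function $\mathcal H$ may jump across $\psi=0$ for $d/2<X<3d$. We separate the two sides by walls. By Lemma 9, the region
$$\Sigma=\{d/8\le X\le5d,\ |\theta|\le\tfrac78\}$$
lies in a fixed compact subset of the gap. There $\theta$ is harmonic, with uniformly bounded derivatives.

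In a sun neck, fix $Y_0>0$ such that $|\theta|<\frac14$ for $|Y|\le Y_0$ and $d/8\le X\le5d$. Choose smooth odd functions $g,g_0$, independent of $h$, such that:

- $g=0$ on $[0,\frac12]$, $g'>0$ on $(\frac12,\infty)$, and $g(s)=s-\frac14$ for $s\ge\frac78$;
- $g_0'>0$ on $(-Y_0,Y_0)$, and $g_0=\frac14$ on $[Y_0,\infty)$.

In a ring neck take $g_0=0$, and choose $g$ in the same way but with $g(s)=s$ for $s\ge\frac78$. Let $\rho_1(X)$ be a cutoff supported in $(d/8,5d)$ and equal to $1$ on $[d/4,4d]$. In $\Sigma$, replace $\psi$ by
$$\psi+h\rho_1(X)\big(g(\theta)+g_0(Y)-\theta\big).$$
The new velocity is $O(h)$ in $C^2(\Sigma)$, so its inertial and viscous terms are $O(h^2)$. In the part of $\Sigma$ outside $d/2<X<3d$, $\mathcal H$ is locally constant and $\sigma=0$, so (18) holds. For $d/2<X<3d$ there are three regions.

- Where $\frac12<|\theta|\le\frac78$, the velocity has been multiplied by $g'(\theta)$. Keep $\mathcal H$ and divide $\sigma$ by $g'(\theta)$.
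- In the channel $|Y|<Y_0$ of a sun neck, $u=(hg_0'(Y),0)$. Take $\mathcal H=p_0(X)$, smooth and nonincreasing from $hB(0)+thD(0)$ at $X=d/2$ to $hB(0)$ at $X=3d$. Put $\sigma=-p_0'/(hg_0')$.
- In the rest, $u=0$. Put $\sigma=\infty$, and extend $\mathcal H$ across these walls as a Lipschitz function.

Then (18) holds throughout $\Sigma$.

Finally, cut off $\psi-1$ in the collar of $\partial\mathbb D$ where it is harmonic and $O(h)$. This also costs $O(h^2)$. Extend $u$ and $\sigma$ by zero, and $p$ by a constant.

**Step 4: the unstable region.** Let $M,R,\kappa$ be as in Proposition 6, and put $\ell=c_1h$. In one sun channel, consider the window $\mathcal W=(d,2d)\times(-Y_0/2,Y_0/2)$. For a large constant $c_1$, we can choose $g_0$ and $p_0$ so that on $\mathcal W$
$$hg_0'=\frac{M\nu}\ell=\frac{M\Lambda}{c_1}h,\qquad -p_0'=\frac{2R\nu^2}{\ell^3}=\frac{2R\Lambda^2}{c_1^3}h.$$
The second choice is possible because the available head $thD(0)$ is at least $ch$, by (16).

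Take $\rho,\rho_2\in C_c^\infty(\mathcal W)$ with values in $[0,1]$, with $\rho\neq0$ and $\rho_2=1$ near $\operatorname{supp}\rho$. Add $-\nu R\rho_2\cos(Y/\ell)$ to the stream function. In $\mathcal W$ the velocity becomes
$$u=\frac\nu\ell\big(M+R\rho_2\sin(Y/\ell),\,0\big)+O(\nu).$$
For $\varepsilon\in[-1,1]$, replace the drag in $\mathcal W$ by
$$\sigma=\frac{\nu R}{\ell^2}\cdot\frac{2-\rho_2\sin(Y/\ell)+\varepsilon\rho\cos(\kappa X/\ell)}{M+R\rho_2\sin(Y/\ell)}\ge0,$$
and subtract $\varepsilon R\nu^2\kappa^{-1}\ell^{-2}\rho\sin(\kappa X/\ell)$ from $p$. The terms of order $\nu^2/\ell^3$ in (18) cancel. All other terms, including $u\cdot\nabla u$, are $O(\nu^2/\ell^2)=O(h^2)$.

So (18) holds everywhere, uniformly in $\varepsilon$. Also $\|\nabla u\|_\infty\le C$, by (17) and because $\nu/\ell^2$ is constant.

**Step 5: conclusion.** The Grashof number of $f$ is at most $Ch^2/\nu^2\le Ch^{-2}$. Measure lengths in units of $\ell$ and velocities in units of $\nu/\ell$, using the coordinates $(X,Y)$. The hypotheses of Proposition 6 then hold. So for every small $h$, some $\varepsilon$ gives a steady state of index at least $ch^{-2}$.

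Now fix $h$ and apply Lemmas 5 and 4. They give a perforated smooth domain with zero drag, and a no-slip steady state of index at least $ch^{-2}$ whose Grashof number is at most $2Ch^{-2}$.

To make the force smooth, replace this steady state by its projection onto sufficiently many Stokes eigenfunctions, and define the divergence-free force by the equation. The forces converge in $L^2$. The lower bound on the index persists, by the resolvent argument of Lemma 4. Taking $h$ to be a suitable multiple of $G^{-1/2}$ proves Theorem 1. ∎

**Proof of Corollary 2.** Let $\Omega_0$ be the unit disc and $r_0=\frac12$. Suppose that $\Omega_{j-1}$ is smooth and contains $\{|x|\le r_{j-1}\}$. Apply Theorem 1 with a disc $O_j\Subset\{0<|x|<r_{j-1}\}$, and let $c_j$ be the resulting constant. Choose $G_j\ge j$ so large that the theorem applies and $c_j\alpha(2G_j)\ge j$. Let $\Omega_j$ be the perforated domain obtained for $G=G_j$.

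Divergence-free test fields vanishing near $0$ are dense in $V(\Omega_j)$. This follows from the correctors of Lemma 5, whose Dirichlet energy is $O(1/\log(\epsilon/a))$ for a hole of radius $a$. So any sequence of domains lying between $\Omega_j\setminus\{|x|\le r\}$ and $\Omega_j$, with $r\to0$, converges to $\Omega_j$ as media.

By Lemma 4, we can therefore choose $r_j<r_{j-1}/2$, with $\{|x|\le r_j\}\subset\Omega_j$, such that every domain between $\Omega_j\setminus\{|x|\le r_j\}$ and $\Omega_j$ has a steady state of index at least $c_jG_j$ and Grashof number at most $2G_j$.

The domain $\Omega_*=\bigcap_j\Omega_j\setminus\{0\}$ is open and connected, and its boundary is smooth except at $0$. It lies in the above range for every $j$. Hence
$$\frac{\alpha(2G_j)\,\mathcal D(\Omega_*,2G_j)}{2G_j}\ge\frac j2.\qquad∎$$
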